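# Subgroups of few-relator groups with large torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group defined by $s$ relators, each a sufficiently high power, is locally quasiconvex, coherent and subgroup separable, and that its torsion-free subgroups of bounded rank are free. The bound on the exponents depends on $s$ but not on the relators.

## 1. Introduction

Relators that are high powers tend to make the subgroups of a group resemble those of a free group. Kapovich and Schupp [13] proved freeness theorems of this kind for Coxeter groups, Artin groups and one-relator groups with torsion, and quasiconvexity and separability theorems for Coxeter groups. Their exponents grow with the rank of the subgroup and, in the one-relator case, with the number of occurrences of a letter in the relator. McCammond and Wise [17] treated all finitely generated subgroups, but their exponents grow with the lengths of the relators.

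For a single relator these dependences are now known to be unnecessary. In this paper we remove the dependence on the words for any number of relators.

**Definition 1.1.** A presentation
$$(\dagger)\qquad G=\langle a_1,\dots,a_d\mid r_1^{n_1},\dots,r_s^{n_s}\rangle,\qquad n_i\ge1,$$
is *$N$-large* if one of the following holds:

(I) every $r_i$ has order at least $N$ in $G$;

(II) the exponents $n_1,\dots,n_s$ have a common odd divisor $n\ge N$.

In (II) the words are arbitrary. They may be proper powers, overlap heavily, or contain large powers of one another. Some hypothesis beyond the size of the exponents is needed, since $r^p=r^q=1$ with $p,q$ coprime imposes $r=1$.

A word-hyperbolic group is *locally quasiconvex* if all its finitely generated subgroups are quasiconvex.

**Theorem A.** *For every $s$ there is $N=N(s)$ such that every group with an $N$-large presentation $(\dagger)$ is word-hyperbolic and locally quasiconvex. In particular it is coherent, has the Howson property and has solvable subgroup membership problem.*

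**Theorem B.** *For every $s$ there is $N=N(s)$ such that every finitely generated subgroup of a group with an $N$-large presentation $(\dagger)$ is separable.*

The bound must depend on $s$: for each $m\ge3$, the Coxeter groups of large rank with all labels $m$ are incoherent [12], and their rotation subgroups are presented by $m$-th powers.

Write $b_1$ for the rational first Betti number.

**Theorem C.** *For all $s$ and $k$ there is $N=N(s,k)$ such that, in a group with an $N$-large presentation $(\dagger)$, every finitely generated torsion-free subgroup $H$ with $b_1(H)\le k$ is free. In particular every $k$-generated torsion-free subgroup is free.*

Behind these results is a uniform substitute for Stallings graphs.

**Theorem D.** *For every $s$ there are $N$ and $\lambda$ with the following property. If $(\dagger)$ is $N$-large, then every finitely generated torsion-free subgroup $H\le G$ is represented by a finite labeled graph $\Gamma$ such that $b_1(\Gamma)\le\lambda\, b_1(H)$ and every $h\in H$ is represented by a based loop of length at most $\lambda|h|$.*

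For $s=1$, coherence is due to Louder and Wilton [16] and Wise [21], and local quasiconvexity and subgroup separability are due to Linton [14]. These results hold for all exponents at least two. The coherence proofs rest on the $w$-cycles inequality [11, 15], which comes from orderability properties of one-relator groups and has no analogue for arbitrary pairs of words. For $s\ge2$ I know of no earlier result on subgroups with a bound independent of the words. Hyperbolicity for odd exponents is essentially contained in the theory of Burnside groups [18, 9, 6]; the point of the theorems is what they say about subgroups. The proof gives no explicit $N$, and I do not know whether "odd" can be dropped from (II).

The method is as follows. We impose the relators in at most $s$ stages, in order of length, using scale-free small cancellation theory [9, 6]. At its own scale each stage looks like a tree of circles, as in [19]. The main new ingredient is a counting argument that replaces orderability. Every long geodesic has a point at which it is aperiodic at all scales, a coarse form of the critical factorization theorem [5], and an arc of a subgroup graph can pass that point in only boundedly many ways. It follows that a subgroup contains few essential relators compared with its first Betti number. We then add relators to a subgroup as in [17] and remove the superfluous ones by minimality, as in the Arzhantseva–Olshanskii method [2, 13]. To pass from torsion-free subgroups to all subgroups we cubulate, using a variant of Wise's walls [20].

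## 2. Sequences of hyperbolic groups

**Convention 2.1.** Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Every object depends on a suppressed index $\nu$, and assertions are meant for $\omega$-almost all $\nu$. A *constant* does not depend on $\nu$. We write $a\lesssim b$ or $a=O(b)$ if $a/b$ is at most a constant, $a\asymp b$ if $a\lesssim b\lesssim a$, and $a\ll b$ or $a=o(b)$ if $\lim_\omega a/b=0$. A set has *bounded size* if its cardinality is $O(1)$.

Two principles are used without comment.

- An estimate that holds for every sequence of choices holds uniformly over all choices, since we may make a nearly worst choice for each $\nu$.
- An assertion that holds whenever $a\ll b$ holds whenever $\kappa a\le b$, for some constant $\kappa$. Otherwise there would be counterexamples with $\kappa\to\infty$.

**Convention 2.2.** $F$ is a free group with a finite basis, $G$ is a quotient of $F$, and $X$ is its Cayley graph. Triangles in $X$ are $\delta$-slim, with $\delta\ge1$. We use the standard facts on projections and on the stability of local quasigeodesics [4], in which all errors are $O(\delta)$. An edge-path is *$\lambda$-taut* if the length of each subpath is at most $\lambda$ times the distance between its endpoints. It is *taut* if this holds for a constant $\lambda$.

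An *elementary subgroup* is a maximal infinite virtually cyclic subgroup. An element $g$ of infinite order lies in exactly one, $E(g)$. For elementary $E$ we use the following notation.

- The *axis* $A_E$ is the union of the geodesics joining the two limit points of $E$, and $A_g=A_{E(g)}$.
- $E^+$ is the subgroup fixing both limit points and $\Phi(E)$ is its torsion subgroup, so $E^+/\Phi(E)\cong\mathbb Z$.
- $\ell(g)$ is the stable length of $g$, $\ell(E)$ is its least positive value on $E$, and $t_E=\max(\delta,\ell(E))$.

The *overlap* $\operatorname{ov}(Y,A)$ is the diameter of the nearest-point projection of $Y$ to $A$.

For a geodesic segment $\sigma$, let $S(\sigma,t)$ be the set of elements moving both endpoints of $\sigma$ by at most $t$. For $t\geq\delta$, such an element acts on the points far from the ends of $\sigma$ as a shift along $\sigma$ by $O(t)$, with error at most an absolute multiple of $\delta$.

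**Definition 2.3.** The pair $(G,\delta)$ is *tame* if the following hold.

(T1) Let $|\sigma|\gg\delta$ and $t\lesssim\delta$. Then $S(\sigma,t)$ contains no nontrivial subgroup of odd order. Moreover, either it has bounded size, or it lies in an elementary subgroup $E$ such that $\Phi(E)$ has bounded size and $A_E$ passes within $O(\delta)$ of the midpoint of $\sigma$.

(T2) Every $g$ of infinite order is conjugate to an element of length $O(\ell(g))$.

Clearly $(F,1)$ is tame.

**Lemma 2.4.** *If $(G,\delta)$ is tame, there is a constant $\kappa$ such that:*

(a) *Every $\Phi(E)$ is a $2$-group of order at most $\kappa$.*

(b) *If $t\ge\delta$, $|\sigma|\ge2\kappa t$ and $|S(\sigma,t)|>\kappa$, then $S(\sigma,t)$ lies in an elementary subgroup $E$ with $\ell(E)\le t$. The points of $\sigma$ at distance at least $\kappa t$ from its ends lie within $\kappa\delta$ of $A_E$.*

(c) *$\operatorname{ov}(A_E,A_{E'})\lesssim t_E+t_{E'}$ whenever $E\ne E'$.*

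*Proof.* Part (a) follows from (T1), since $\Phi(E)$ moves every point of $A_E$ by $O(\delta)$.

For (b), let $S=S(\sigma,t)$ have unbounded size, and let $z\in\sigma$ be at distance $\gg t$ from the ends. Take a subsegment $\sigma'$ centered at $z$ whose length is $\gg t$ and $\ll$ that distance. For an absolute constant $C$, the set $S_0=S(\sigma',C\delta)$ contains all commutators $[g^i,h]$ with $g,h\in S$ and $i$ bounded. It also contains $g^{-1}h$ whenever the shifts of $g,h\in S$ differ by at most $\delta$.

Suppose that $S_0$ has bounded size. Then some $g\in S$ has shift $\gg\delta$, so it has infinite order and $A_g$ passes within $O(\delta)$ of $z$. For $h\in S$, two of the commutators $[g^i,h]$ with $0\le i\le|S_0|$ coincide. Hence $h$ commutes with a power of $g$, and $S\subset E(g)$.

Suppose that $S_0$ has unbounded size. Let $\sigma''$ be the middle half of $\sigma'$. For a large constant $C'$, the set $S(\sigma'',C'\delta)$ contains $S_0S_0$ and its conjugates by elements of $S$. By (T1) it lies in some $E$ whose axis passes within $O(\delta)$ of $z$. Some $u\in S_0S_0$ has infinite order, and $huh^{-1}\in E$ for $h\in S$. Hence $S\subset E$.

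In both cases $\ell(E)\ll t$, because unboundedly many elements of $E$ move $z$ by $O(t)$. This proves (b).

For (c), suppose the axes follow each other along $\sigma$ with $|\sigma|\gg t_E+t_{E'}$. Applying (b) with $t_E+t_{E'}\ll t\ll|\sigma|$ gives $E=E'$. $\square$

By (a), for $t\ge\delta$ at most $O(1+t/\ell(E))$ elements of $E$ move a given point near $A_E$ by at most $t$.

## 3. Small cancellation theory and fillings

**Definition 3.1.** Let $(G,\delta)$ be tame and $R\gg\delta$. A *filling at scale $R$* is specified by boundedly many conjugacy classes of elementary subgroups $E$, called *filled*, and an equivariant choice of infinite cyclic normal subgroups $\langle\rho_E\rangle\lhd E$, such that
$$\ell(E)\ll R\asymp\ell(\rho_E).$$
For $A=A_E$ put $\rho_A=\rho_E$ and $R_A=\ell(\rho_E)$. Let $K$ be the subgroup generated by all the $\rho_A$. Put $\bar G=G/K$ and $\bar X=K\backslash X$.

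Until the end of Section 6 we fix a filling. By Lemma 2.4(c), distinct filled axes have overlap $o(R)$. We use the following form of Greendlinger's Lemma. It is [7, Theorem 3.5] after rescaling the metric; see also [9] and [8, Section 5].

**Theorem 3.2.** *For every $\eta>0$ there is $\theta>0$ with the following property. Let a group with a locally finite $\delta$-hyperbolic Cayley graph $X$ be given, with finitely many conjugacy classes of pairs $(E,\langle\rho_E\rangle)$, where the $E$ are distinct elementary subgroups and $\langle\rho_E\rangle\lhd E$ is infinite cyclic. Suppose that $\delta$ and the overlaps of their distinct axes are at most $\theta\min R_A$. Then for every $x\in X$ and $k\in K-\{1\}$, one of these axes $A$ satisfies $\operatorname{ov}(\{x,kx\},A)\ge(1-\eta)R_A$.*

In our setting the overlap is thus at least $R_A-o(R)$. Hence there is a constant $c>0$ such that each $R_A\ge cR$ and each nontrivial element of $K$ moves every point by at least $cR$. It also follows that $K$ is torsion-free and that $K\cap E=\langle\rho_E\rangle$ for filled $E$.

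Choose base points in $X$, divide the metrics of $X$ and $\bar X$ by $R$, and take ultralimits $T$ and $\bar T$. We call these *cones*. The space $T$ is an $\mathbb R$-tree, and $T\to\bar T$ is a locally isometric covering. Limits of filled axes are lines in $T$, any two of which share at most one point. Their images in $\bar T$ are called *circles*; the lengths of the circles lie between two positive constants.

By Theorem 3.2, a segment of $T$ joining distinct points of a fiber contains a full period of one of these lines. So circles are embedded, and every simple closed curve in $\bar T$ is a circle. Two circles that share an arc coincide.

**Lemma 3.3.** *Let $\gamma$ be a geodesic segment or line in $\bar T$. Let $\alpha$ be an embedded, locally rectifiable path with the same endpoints, or a proper bi-infinite such path at finite Hausdorff distance from $\gamma$. Then $\alpha$ is obtained from $\gamma$ by replacing a locally finite family of arcs $\gamma\cap C$, where $C$ is a circle, by their complementary arcs in $C$.*

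*Proof.* A proper embedded ray at bounded distance from $\gamma$ meets $\gamma$ in an unbounded set, since otherwise there would be arbitrarily long simple closed curves. So each component of $\alpha-\gamma$ forms a simple closed curve with a subarc of $\gamma$. This curve is a circle $C$, and the subarc is $\gamma\cap C$. These subarcs have disjoint interiors, and the components have length at least $c/2$. Thus $\alpha$ lies in a locally finite chain of circles strung on $\gamma$, where the assertion is clear. $\square$

If $\alpha$ is $\lambda$-bi-Lipschitz, the replaced arcs have length at least $c/2\lambda$. So *only finitely many $\lambda$-bi-Lipschitz arcs join two given points of $\bar T$.*

**Lemma 3.4.** *The graph $\bar X$ is $\bar\delta$-hyperbolic for some $\bar\delta\asymp R$. If $\varepsilon>0$ is a constant and $\operatorname{ov}(\{x,y\},A)\le(1-\varepsilon)R_A$ for all filled $A$, then $d(x,y)\lesssim d(\bar x,\bar y)$.*

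*Proof.* By Lemma 3.3, triangles in $\bar T$ are $C$-slim, where $C$ bounds the lengths of circles. So for every constant $\Lambda$, balls of radius $\Lambda R$ in $\bar X$ are $O(R)$-hyperbolic, with implied constant independent of $\Lambda$. Also $\pi_1\bar X$ is normally generated by loops of length $O(R)$. Now apply the Cartan–Hadamard theorem [6, Theorem A.1]: if $\varrho>10^7\delta_0$, a $10^{-5}\varrho$-simply connected length space whose $\varrho$-balls are $\delta_0$-hyperbolic is $300\delta_0$-hyperbolic.

The second assertion is clear if $d(x,y)\ll R$. If $d(x,y)\asymp R$, the limit of $[x,y]$ contains no full period, so it embeds in $\bar T$. By Lemma 3.3 its image is $\varepsilon^{-1}$-bi-Lipschitz. The case $d(x,y)\gg R$ follows by stability of local quasigeodesics. $\square$

**Lemma 3.5.** *Every $\bar g\in\bar G$ has a lift $g$ that has finite order, or lies in a filled subgroup, or satisfies $\operatorname{ov}(A_g,A)\le0.9R_A$ for all filled $A$. In the last case $\bar g$ has infinite order and $\ell(g)\lesssim\ell(\bar g)$.*

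*Proof.* Choose $g$ with $\ell(g)$ within $\delta$ of the infimum over all lifts. Suppose that $g$ has infinite order, that $\operatorname{ov}(A_g,A)>0.9R_A$, and that $gA\ne A$. Since $\operatorname{ov}(gA,A)\ll R$, we have $\ell(g)\ge0.8R_A$. Let $x$ be the initial point of the overlap. For one choice of sign,
$$d(\rho_A^{\pm1}x,gx)\le\ell(g)-0.6R_A+O(\delta),$$
contrary to the choice of $g$. The last assertion follows from Lemma 3.4. $\square$

**Proposition 3.6.** *The pair $(\bar G,\bar\delta)$ is tame.*

*Proof.* Let $\sigma$ be a geodesic in $\bar X$ with $|\sigma|\gg R$, and let $S=S(\sigma,t)$ with $t\lesssim R$. In the cone based at its midpoint, $\sigma$ gives a line $\gamma$. Let $Z$ be the union of $\gamma$ and the circles that it bisects. By Lemma 3.3, $Z$ is the union of the geodesic lines parallel to $\gamma$. It is a locally finite graph, and the elements of $S$ preserve $Z$ and its two ends.

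Let $\sigma_0$ be the central subsegment of length $\Lambda R$, and let $\tilde\sigma_0$ be a lift to $X$. Here $\Lambda$ is a large constant, and $\eta$ will be a small one. An element of $\bar G$ that moves each point of $\sigma_0$ by at most $\eta R$ has a unique lift that does the same to $\tilde\sigma_0$.

If $S$ contains a finite subgroup, the squares of its elements act trivially on $Z$. So a subgroup of odd order in $S$ moves $\sigma_0$ by $o(R)$ and lifts isomorphically to $G$. The lifted group is finite, so it moves the middle of $\tilde\sigma_0$ by $O(\delta)$. It is trivial by (T1).

Now suppose that $S$ has unbounded size. The limits of the paths $g\sigma_0$, $g\in S$, lie in a compact part of $Z$. So $S$ is covered by boundedly many subsets, in each of which any two elements agree on $\sigma_0$ up to $\eta R$. Hence $S(\tilde\sigma_0,\eta R)$ has unbounded size.

By Lemma 2.4(b), this set lies in some $E$ with $\ell(E)\ll R$, and $A_E$ follows all but the ends of $\tilde\sigma_0$. By Lemma 2.4(c), $E$ does not depend on $\Lambda$. It is not filled, because $\sigma$ is geodesic. Thus $A_E$ has overlap $o(R)$ with every filled axis.

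By Lemma 3.4, $E$ embeds in $\bar G$, and $\ell(g)\lesssim\ell(\bar g)$ for $g\in E$. Moreover $\gamma$ shares no arc with a circle, so $Z=\gamma$. Note that *every element of $\bar G$ that fixes $\gamma$ pointwise lies in the image of $E$*, since it lifts to $S(\tilde\sigma_0,\eta R)$.

Take $u\in E$ with $\ell(u)=\ell(E)$, and put $\bar E=E(\bar u)$. For $h\in S$, the element $h\bar uh^{-1}$ fixes $\gamma$ pointwise, so $h\in\bar E$. The group $\Phi(\bar E)$ also fixes $\gamma$ pointwise, so it has bounded size. This proves (T1).

Property (T2) follows from hyperbolicity if $\ell(\bar g)\gtrsim R$. If $0<\ell(\bar g)\ll R$, apply the above to a segment of the axis of $\bar g$. Then $\bar g$ fixes $\gamma$ pointwise, so it is the image of some $g\in E$ with $\ell(g)\lesssim\ell(\bar g)$. Now use (T2) in $G$. $\square$

## 4. Counting paths in labeled graphs

Let $\Gamma$ be a finite connected graph with edges labeled by the generators. We mark a nonempty set of *nodes* that includes all vertices of valence other than two. The nodes cut $\Gamma$ into *arcs*. Let $\|\Gamma\|$ be the number of nodes and arcs.

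A *reading* is a path in $\Gamma$ together with a path in $X$ having the same label. Geometric terms applied to a reading refer to its path in $X$. A reading visits a sequence of pairs (vertex of $\Gamma$, vertex of $X$), and two readings are *disjoint* if they visit no common pair.

**Definition 4.1.** The pair $(G,\delta)$ has the *marker property* if the following holds for all constants $\lambda,C$. Let $|\sigma|\gg\delta$, let $z$ be the midpoint of $\sigma$, and let $\sigma_C$ be the subsegment of radius $C\delta$ about $z$. Consider pairwise disjoint $\lambda$-taut readings whose endpoints are within $O(\delta)$ of those of $\sigma$, and each of which visits a node within $C\delta$ of $z$. Then their number is
$$\lesssim\|\Gamma\|\cdot|S(\sigma_C,10\delta)|.$$

The pair $(F,1)$ has this property, since the readings are geodesics and only $O(\|\Gamma\|)$ pairs are available for the node.

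The *depth* of a point in an interval of $\mathbb R$ is its distance from the complement.

**Lemma 4.2.** *Let $I_j$ be finitely many closed intervals with weights $t_j>0$, such that $|I_j\cap I_k|\le\kappa'\max(t_j,t_k)$ for $j\ne k$. If an interval $J$ lies in no $I_j$, then some $z\in J$ has depth at most $2\kappa't_j$ in every $I_j$.*

*Proof.* Discard every $I_j$ in which no point of $J$ has depth greater than $2\kappa't_j$. If any remain, let $I$ be one of greatest weight $t$. Then $J$ contains an end segment $J'$ of $I$ of length $2\kappa't$. The points of $J'$ have depth at most $2\kappa't$ in $I$, and $J'$ lies in no other remaining interval. Apply induction to $J'$ and those intervals. $\square$

**Proposition 4.3.** *Let $(G,\delta)$ be tame with the marker property, and let $\lambda$ be a constant. Let $\sigma$ be a geodesic of length $L\gg\delta$, and let $d\asymp L$. Consider pairwise disjoint $\lambda$-taut readings whose endpoints are within $o(L)$ of those of $\sigma$, and each of which visits a node. Then their number is $\lesssim\|\Gamma\|\cdot|S(\sigma,d)|$.*

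*Proof.* We may assume $d\le L$. Let $J$ be $\sigma$ with a segment of length $d/10$ removed from each end.

For an elementary subgroup $E$, let $I_E$ be the smallest subsegment of $\sigma$ containing all points of $\sigma$ within $\kappa\delta$ of $A_E$. By Lemma 2.4(c), these intervals with weights $t_E$ satisfy the overlap condition of Lemma 4.2 for a constant $\kappa'$. Put $\kappa_1=\kappa+3\kappa'$ and $t_0=\theta d$, with $\theta$ a small constant.

At most one $I_E$ with $t_E\le t_0$ contains $J$. If there is one, call $E$ *exceptional* and put $\mu=1+L/\ell(E)$. Otherwise put $\mu=1$. In the exceptional case $S(\sigma,d)$ contains all elements of $E^+$ of stable length at most $d/2$. So in both cases $\mu\lesssim|S(\sigma,d)|$.

Apply Lemma 4.2 to $J$ and the non-exceptional intervals of weight at most $t_0$, obtaining $z\in J$. Let $S(z,t)$ be the set of elements that move by at most $t$ both points of $\sigma$ at distance $\kappa_1t$ from $z$.

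**Claim.** $|S(z,t)|\lesssim\mu$ for $\delta\le t\le t_0$.

Indeed, if $|S(z,t)|>\kappa$, then Lemma 2.4(b) puts $S(z,t)$ in some $E$ with $t_E\le t$, and $z$ has depth at least $3\kappa't$ in $I_E$. So $E$ is exceptional, and the Claim follows.

On each reading *mark* a vertex within $O(\delta)$ of $z$. Let $C$ be a large constant. By the marker property and the Claim, at most $O(\|\Gamma\|\mu)$ readings visit a node within $C\delta$ of the mark.

For each of the other readings, the mark lies in an oriented arc of $\Gamma$. It is more than $C\delta$ from both ends of the arc, and within $O(L)$ of one of them. So we can choose $O(\|\Gamma\|)$ oriented subpaths $f$ of arcs, each of length at most $t_0$, such that every such mark lies in some $f$ at distance at least $C\delta$ from its ends. The reading then contains $f$, and follows $\sigma$ while it traverses $f$. It remains to show that $O(\mu)$ readings belong to a given $f$.

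Fix a path $\tilde f$ in $X$ with the label of $f$. The $i$-th reading traverses $f$ along $g_i\tilde f$, and the $g_i$ are distinct by disjointness. Let reading $0$ be the one whose mark is farthest from the ends of $f$, say at distance $a\ge C\delta$. All the marks lie in $2C$ subintervals of $f$ of length $a/C$.

If the marks of readings $i$ and $j$ lie in the same subinterval, then $g_i\tilde f$ and $g_j\tilde f$ run along $\sigma$ in the same direction, with offset $O(a/C)$. So $g_i^{-1}g_j$ moves every point of $\tilde f$ by $O(a/C)$. Hence $g_0g_i^{-1}g_jg_0^{-1}$ moves every point of $\sigma$ within $a/2\lambda$ of $z$ by $O(a/C)$. These implied constants do not depend on $C$.

For large $C$, these elements therefore lie in a single set $S(z,t)$ with $\delta\le t\le t_0$. By the Claim, each subinterval contains $O(\mu)$ marks. $\square$

**Proposition 4.4.** *If $(G,\delta)$ has the marker property, then so does $(\bar G,\bar\delta)$.*

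*Proof.* Take $\sigma$, $z$ and readings in $\bar X$ as in Definition 4.1. Let $\gamma$ be the limit of $\sigma$ in the cone based at $z$. Choose vertices $x,y\in\sigma$ on opposite sides of $z$, at distance $O(R)$ but more than $2C\bar\delta$ from $z$, whose limits are not interior to any arc shared by $\gamma$ and a circle.

By Lemma 3.3, every reading passes within $o(R)$ of $x$ and of $y$, and visits a node in between. Keep only this part, and lift it to $X$ so that it starts within $o(R)$ of a fixed lift $\tilde x$. It ends within $o(R)$ of a lift $\tilde y$ of $y$. The lifted readings are still $\lambda$-taut and disjoint.

Only boundedly many $\tilde y$ occur. Otherwise infinitely many $\lambda$-bi-Lipschitz arcs would join the limits of $x$ and $y$.

For each $\tilde y$, Proposition 4.3 bounds the number of readings by $O(\|\Gamma\|\cdot|S([\tilde x,\tilde y],\eta R)|)$, where $\eta$ is any small constant. The set $S([\tilde x,\tilde y],\eta R)$ injects into $\bar G$. Its image moves $x$ and $y$ by at most $\bar\delta$, and so lies in $S(\sigma_C,10\bar\delta)$. $\square$

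## 5. Representing subgroups by small graphs

**Definition 5.1.** A *core* for $H\le G$ is a connected $H$-invariant subgraph $\Delta\subset X$ containing $1$, such that $\Gamma=H\backslash\Delta$ is finite. The pair $(G,\delta)$ has *small cores* if there is a constant $\lambda$ such that every finitely generated torsion-free $H\le G$ has a core satisfying:

(i) $d_\Delta(x,y)\le\lambda(d(x,y)+\delta)$ for all $x,y\in\Delta$;

(ii) any two points of $H$ are joined by a $\lambda$-taut path in $\Delta$;

(iii) $b_1(\Gamma)\le\lambda\,b_1(H)$.

Stallings graphs show that $(F,1)$ has small cores.

By (i), $\Delta$ is $O(\delta)$-hyperbolic. Replace $\Delta$ by a suitable $O(\delta)$-neighborhood, in $\Delta$, of the union of the $\Delta$-geodesics between points of $H$. Then delete hanging trees. This preserves (i)–(iii), with a larger constant.

So we may assume that $\Delta$ lies within $O(\delta)$ of the union of the geodesics between points of $H$. As nodes we take the base vertex and the vertices of valence at least three. Then $\|\Gamma\|\lesssim b_1(H)$ for $H\ne1$.

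**Proposition 5.2.** *If $(G,\delta)$ has the marker property and small cores, then $(\bar G,\bar\delta)$ has small cores. Moreover, every finitely generated torsion-free $\bar H\le\bar G$ with $b_1(\bar H)=O(1)$ is isomorphic to a subgroup of $G$.*

We first prepare two lemmas. We may assume $\bar H\neq1$. A *lift* is a finitely generated subgroup $H\le G$ that maps onto $\bar H$. It is torsion-free, and $H\cap E\le\langle\rho_E\rangle$ for filled $E$. Give each lift a core $\Delta$ as above.

Fix a small constant $\varepsilon>0$. A filled axis $A$ is a *cell* of $H$ if $\rho_A\in H$. It is a *shell* of $H$ if $\operatorname{ov}(H,A)\ge(1-\varepsilon)R_A$. We call $H$ *closed* if every shell is a cell.

Fix $L$ with $t_E\ll L\ll R$ for all filled $E$. An arc of $\Gamma$ or $\Delta$ is *long* if it has length at least $L$.

A long arc $e$ separates $\Delta$. Otherwise a shortest cycle through $e$ would be isometrically embedded, contrary to hyperbolicity. So the orbit $He$ is dual to a tree $T_e$, on which $H$ acts with trivial edge stabilizers. The vertices of $T_e$ are the components left when the interiors of these arcs are removed. Let $v$ be the one containing $1$, and $H_v$ its stabilizer. By (i), distinct components are at distance $\gtrsim L$ in $X$.

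For a cell $A$, a limit of taut paths from $\rho_A^{-i}$ to $\rho_A^i$ gives a taut line $p_A\subset\Delta$ within $O(\delta)$ of $A$. We say that $A$ *runs through* the long arcs of $p_A$. This set of arcs does not depend on the choice of $p_A$, so it is $\rho_A$-invariant.

Distinct cells have overlap $o(L)$, so at most one cell runs through a given long arc of $\Delta$. Since $H\cap E\le\langle\rho_E\rangle$, the translates of a long arc through which $A$ runs form a single $\langle\rho_A\rangle$-orbit. Let $a(A)$ be the total length of the long arcs of $\Gamma$ through which $A$ runs.

**Lemma 5.3.** *If $\mathcal A$ is a finite set of cells in distinct $H$-orbits, then*
$$R\,|\mathcal A|\lesssim L\,b_1(H)+\sum_{A\in\mathcal A}a(A).$$
*The implied constant does not depend on $H$, $\mathcal A$ or $\varepsilon$.*

*Proof.* We may assume that all the cells are translates $A=g_AA_E$ of one axis. Let $u\in E$ have $\ell(u)=\ell(E)$, and put $m=\ell(\rho_E)/\ell(E)$. Fix a segment $\sigma$ of length $3L$ on a geodesic line in $A_E$.

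For $A\in\mathcal A$ and $0\le i<m$, a subpath of $(g_Au^i)^{-1}p_A$ follows $\sigma$. Together with the corresponding path in $\Gamma$, it gives a taut reading. The cosets $Hg_Au^i$ are distinct, so these $m|\mathcal A|$ readings are disjoint.

By Lemma 2.4(b), $|S(\sigma,L/\kappa)|\lesssim L/\ell(E)$. So by Proposition 4.3, at most $O(\|\Gamma\|L/\ell(E))$ of the readings visit a node.

Each of the others lies in a long arc. For fixed $A$, the segments $g_Au^i\sigma$ occur at positions $i\ell(E)+O(\delta)$ along one period of $A$. So at most $O(a(A)/\ell(E))$ of them lie along long arcs. Adding and multiplying by $\ell(E)$ gives the result. $\square$

**Lemma 5.4.** *Let $e$ be a long arc and $H'\le H_v$. Suppose that a cell $A$ of $H$ is a shell of $H'$.*

(a) *There is a segment of $A$ of length $(1-\varepsilon)R_A-O(\delta)$, depending only on $A$ and $H'$, that has overlap $O(\delta)$ with every translate of $e$ through which $A$ runs.*

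(b) *If $A$ runs through no translate of $e$, then $\rho_A\in H_v$.*

*Proof.* Take two points of $H'$ that witness the shell, and join them by a taut path in $\Delta$. This path lies in $v$, and it follows $A$ along a segment of the stated length. Now (a) follows from (i). In case (b), $p_A$ lies in a single component. That component must be $v$, and it also contains $\rho_Ap_A$. $\square$

*Proof of Proposition 5.2.*

**Claim 1.** There is a closed lift.

Start with any lift $H_0$. As long as $H_{j-1}$ has a shell $A_j$ that is not a cell, put $H_j=\langle H_{j-1},\rho_{A_j}\rangle$. We show that, for each fixed $\nu$, this strictly increasing chain is finite.

Consider $H=H_j$ and its core. Represent fixed generators of $H_0$ by taut loops in $\Gamma$. Their total length is at most a number $\Lambda_0$ independent of $j$. Call the arcs used by these loops *old*. Let $\mathcal A$ consist of the first representative, in the list $A_1,\dots,A_j$, of each $H$-orbit that meets the list.

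Let $e$ be a long arc that is not old, so that $H_0\le H_v$. By induction and Lemma 5.4(b), $H_i\le H_v$ as long as none of $A_1,\dots,A_i$ runs through a translate of $e$.

One of the axes must run through a translate of $e$. Otherwise $H=H_v$, and the middle of $e$ would be at distance $\gg\delta$ from all geodesics between points of $H$. The first such axis $A_i$ belongs to $\mathcal A$, since all cells running through translates of $e$ lie in one orbit.

Apply Lemma 5.4(a) with $H'=H_{i-1}$. The resulting segment does not depend on $e$. Hence the long arcs of $\Gamma$ that are not old and through which $A_i$ runs have total length $O(\varepsilon R)$. Therefore
$$\sum_{A\in\mathcal A}a(A)\lesssim\varepsilon R|\mathcal A|+\Lambda_0.$$
Also $b_1(H)\le b_1(H_0)+|\mathcal A|$. For small $\varepsilon$, Lemma 5.3 now bounds $|\mathcal A|$ independently of $j$, and hence bounds $\|\Gamma\|$.

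Every arc is shorter than $L$, or is old, or has length $O(\varepsilon R)$. So the size of $\Gamma$ is bounded independently of $j$. There are only finitely many labeled graphs of that size, which proves Claim 1.

Now let $H$ be a closed lift of least rank.

**Claim 2.** No cell $A$ runs through an arc whose endpoints are at distance at least $2\varepsilon R_A$.

Suppose that $e$ is such an arc. Then $\rho_A$ has translation length one on $T_e$. So $H$ is transitive on the vertices of $T_e$ and, after translating $A$, we have $H=H_v*\langle\rho_A\rangle$. Thus $H_v$ is a lift, and it has smaller rank by Grushko's theorem.

Let $B$ be a shell of $H_v$. It is a shell of $H$, and hence a cell of $H$. If $B$ ran through a translate of $e$, it would be a translate of $A$. The gaps along $B$ between consecutive translates of $e$ would then have length at most $(1-2\varepsilon)R_B+O(\delta)$, contrary to Lemma 5.4(a). So $\rho_B\in H_v$ by Lemma 5.4(b). Thus $H_v$ is closed, contrary to the choice of $H$. This proves Claim 2.

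Let $c(H)$ be the number of orbits of cells. By Claim 2, $\sum a(A)\lesssim\varepsilon R\|\Gamma\|$ for any finite set of orbit representatives. So Lemma 5.3 gives
$$c(H)\le C\varepsilon\,b_1(H),$$
with $C$ independent of $\varepsilon$.

If $1\ne k\in H\cap K$, Theorem 3.2 provides a shell, and hence a cell $A$, such that $\rho_A^{\pm1}k$ is shorter than $k$. So $H\cap K$ is generated by the elements $\rho_A$ of the cells. For small $\varepsilon$ it follows that
$$b_1(\bar H)\ge b_1(H)-c(H)\ge\tfrac12b_1(H).$$
If $b_1(\bar H)=O(1)$, we may take $\varepsilon$ so small that $c(H)<1$. Then $H\cong\bar H$, which is the second assertion.

**Claim 3.** The image $\bar\Delta$ of $\Delta$ is a core for $\bar H$ satisfying (i)–(iii).

Let $x,y\in\Delta$, with $y$ closest to $x$ in its $(H\cap K)$-orbit. Suppose that $\operatorname{ov}(\{x,y\},A)>(1-\varepsilon/2)R_A$ for some filled $A$. Since $\Delta$ lies near geodesics between points of $H$, the axis $A$ is a shell and hence a cell. Then one of $\rho_A^{\pm1}y$ is closer to $x$, a contradiction. So $d(x,y)\lesssim d(\bar x,\bar y)$ by Lemma 3.4.

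This proves (i) for $\bar\Delta$. It also shows that $\Gamma\to\bar H\backslash\bar\Delta$ is an isomorphism, which gives (iii).

For (ii), take $x=1$ and let $y\in H$ be a shortest lift of a given element of $\bar H$. A taut path in $\Delta$ from $1$ to $y$ stays within $O(\delta)$ of $[1,y]$. So Lemma 3.4 applies to every pair of its points, and its image is taut. $\square$

## 6. Walls

A *wall* is a nonempty set $W$ of edges of $X$ that every closed path crosses an even number of times. It divides the vertices into two *sides*.

**Definition 6.1.** The pair $(G,\delta)$ has *enough walls* if, for every set $\mathcal E$ of elementary subgroups of bounded size, there is a $G$-invariant set of walls such that each edge lies in finitely many of them and:

(W1) the walls are $O(\delta)$-quasiconvex;

(W2) $\operatorname{ov}(W,A_E)\lesssim t_E$ for all walls $W$ and all $E\in\mathcal E$;

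(W3) if $|\sigma|\gg\delta$, then $\sigma$ crosses some wall an odd number of times, and this wall projects to $\sigma$ within $O(\delta)$ of the midpoint.

Single edges show that $(F,1)$ has enough walls.

**Proposition 6.2.** *If $(G,\delta)$ has enough walls, then so does $(\bar G,\bar\delta)$.*

*Proof.* For each $\bar E$ in the given set, choose $\bar g\in\bar E$ with $\ell(\bar g)=\ell(\bar E)$, and lift it to $g$ by Lemma 3.5. Take walls in $X$ that satisfy (W2) for the groups $E(g)$ and for the filled subgroups. They have overlap $o(R)$ with filled axes.

If $A_g$ has overlap $\gtrsim R$ with some filled axis $A$, fix one and put $\tau_g=\lim_\omega\operatorname{ov}(A_g,A)/R_A$. Choose a constant $\tau\in(0,1/2)$ different from all the numbers $\tau_g$ and $1-\tau_g$.

Let $E$ be filled, let $u$ generate $E^+$ modulo $\Phi=\Phi(E)$, and put $b=|\Phi|\cdot|\Phi|!$. Then $\langle u^b\rangle$ is normal in $E$. So for each filled axis $A$ we can equivariantly choose elements $z_A^{\pm1}$ that translate $A$ by $\tau R_A+o(R)$.

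A *sided wall* is a pair $(W,U)$, where $U$ is a side of $W$. Suppose that a filled axis $A$ *crosses* $W$, meaning that its two ends lie on different sides. Choose the sign so that $z_A$ translates towards the end in $U$. The *$A$-partner* of $(W,U)$ is the wall $z_AW$ with the side opposite to $z_AU$. This defines an involution without fixed points on the sided walls that $A$ crosses.

Let $\mathcal C$ be a class of the equivalence relation generated by partnership, and let $\hat W$ be the union of its walls. Any two points of $\hat W$ are joined by a path
$$\beta=\beta_0\alpha_1\beta_1\cdots\alpha_k\beta_k.$$
Here each $\beta_i$ is a geodesic with endpoints on a single wall. Each $\alpha_i$ is a segment of a filled axis $A_i$, of length $\tau R_{A_i}+o(R)$, and $A_i\ne A_{i+1}$.

The overlaps of $\alpha_i$ with $\beta_{i-1}$, $\beta_i$ and $\alpha_{i\pm1}$ are $o(R)$. So $\beta$ lies within $o(R)$ of a geodesic that passes along the $\alpha_i$ in order. In particular, distinct members of $\mathcal C$ have walls at distance $\gtrsim R$.

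In any cone, $\beta$ meets limits of filled axes in arcs only along the $\alpha_i$, and these arcs are the fraction $\tau$ of a period. By Lemma 3.4, $\hat W$ maps injectively to $\bar X$, and the images $\bar\beta$ are uniform quasigeodesics. So the image $\bar W$ of $\hat W$ satisfies (W1). The sets $\bar W$ form a $\bar G$-invariant family, with finitely many through each edge.

**Claim 1.** $\bar W$ is a wall.

The image of a closed path $p$ in $X$ crosses $\bar W$ as often as all the paths $kp$, $k\in K$, together cross $\hat W$. This number is even.

Now consider the image of a path from $x\in A$ to $\rho_Ax$. Modulo two, it crosses $\bar W$ as many times as there are pairs consisting of an axis in the orbit $KA$ and a member of $\mathcal C$ that it crosses. Partnership matches these pairs, so this number is even too. Loops of these two kinds normally generate $\pi_1\bar X$.

**Claim 2.** (W2) holds.

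Otherwise some $\bar\beta$ follows the image of $A_g$ within $O(R)$, along a stretch of length $\gg t_{\bar E}$. In a cone based in the middle third of this stretch, the two paths give embedded lines at finite Hausdorff distance. By Lemma 3.3, they share arcs with the same circles, and in each such circle their arcs are equal or complementary.

Suppose that $\tau_g$ is defined. Since $\ell(g)\lesssim t_{\bar E}$, we may base the cone at a $\langle g\rangle$-translate of the chosen overlap. This gives $\tau\in\{\tau_g,1-\tau_g\}$, a contradiction.

Suppose that $\tau_g$ is not defined. Then in every such cone the two lines coincide and share no arc with a circle. So the middle third comes from a single $\beta_i$, and it stays within $o(R)$ of the image of $A_g$. Lifting to $X$, we find that an old wall has overlap $\gg t_{\bar E}\gtrsim t_{E(g)}$ with a translate of $A_g$. This is again a contradiction.

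**Claim 3.** (W3) holds.

Let $\sigma\subset\bar X$ have length $\gg R$, let $\tilde\sigma$ be a lift, and let $\gamma$ be the limit of $\sigma$ in the cone based at its midpoint. If $\gamma$ shares an arc $[x,y]$ with a circle $C$, choose $p$ inside this arc at distance less than $\tau|C|$ from $y$. Otherwise let $p$ be the base point.

Take an old wall $W$ that $\tilde\sigma$ crosses an odd number of times and that projects to $\tilde\sigma$ near the point representing $p$. In the first case, the filled axis that lifts $C$ crosses $W$; choose the side containing its end in the direction of $y$. In the second case choose either side. Let $\bar W$ be the resulting wall.

Consider a path $\bar\beta$ from the crossing point to any point of $\bar W$. Its limit is trivial, or leaves $\gamma$ at once, or starts by running along $C$ for the length $\tau|C|$. In the last case it leaves $\gamma$ at $y$, and it leaves $C$ before reaching $x$.

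By Lemma 3.3 and its proof, the limit neither returns to $\gamma$ nor stays at bounded distance from $\gamma$ forever. Hence $\bar W$ projects to $\sigma$ within $O(R)$ of $p$, and it meets $\sigma$ only within $o(R)$ of $p$. There it agrees with the image of $W$, so $\sigma$ crosses it an odd number of times. $\square$

**Corollary 6.3.** *If $(G,\delta)$ has enough walls, then $G$ is virtually torsion-free and its quasiconvex subgroups are separable.*

*Proof.* The stabilizer of a sided wall acts cocompactly on the wall, so it is quasiconvex. By (W3), any two points of $\partial G$ are separated by the limit set of such a codimension-one subgroup. By [3, Theorem 1.4], $G$ therefore acts properly and cocompactly on a CAT(0) cube complex.

By Agol's theorem [1], a hyperbolic group with such an action has a finite-index subgroup that is the fundamental group of a compact special cube complex. That subgroup is torsion-free, and its quasiconvex subgroups are separable [10]. Separability of quasiconvex subgroups passes to finite-index overgroups. $\square$

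## 7. The main results

Call $(G,\delta)$ *good* if it is tame, has the marker property, small cores and enough walls, and its finitely generated torsion-free subgroups with $b_1=O(1)$ are free. The pair $(F,1)$ is good. By Propositions 3.6, 4.4, 5.2 and 6.2, a filling of a good pair is good.

**Proposition 7.1.** *Let $s$ be a constant, and let $P$ have an $N$-large presentation with $s$ relators, where $N\gg1$. Then $P$ is obtained from $F$ by at most $s$ successive fillings. Hence $(P,\delta)$ is good for some $\delta$.*

*Proof.* In case (I), let $\pi$ be the set of all primes. In case (II), the largest prime power $q=p^a$ dividing $n$ satisfies $q\gg1$; let $\pi$ be the set of primes other than $p$. In both cases $2\in\pi$. A *$\pi$-element* has finite order with all prime factors in $\pi$, and a *$\pi$-power* is a power whose exponent has all prime factors in $\pi$.

A *system* is a list of at most $s$ relations $r_i^{n_i}=1$ that hold in $P$ and satisfy:

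(S1) in case (I), $n_i\ge N$ is the order of $r_i$ in $P$; in case (II), $q$ divides $n_i$;

(S2) if $F\to P'\to P$ is a factorization into surjections, the relations hold in $P'$, and $\ker(P'\to P)$ has no nontrivial $\pi$-element, then $P'=P$.

The given presentation yields a system. Choose a system with as few relations as possible. Subject to this, choose it with $\sum R_i$ least, where $R_i=n_i|r_i|$.

We construct fillings $F=G_0\to G_1\to\cdots$, all mapping onto $P$. At each stage some relations are declared *used*, and the following hold.

1. The used relations hold in $G_j$, and $\ker(G_j\to P)$ has no nontrivial $\pi$-element.
2. If $P'$ is a factorization whose kernel in $P$ has no nontrivial $\pi$-element and in which the used relations hold, then $P'$ is a quotient of $G_j$.
3. $R_i\gg\delta_j$ for every unused relation.

Initially no relation is used. Suppose that $G_j$ has been constructed. Condition 2 gives the following exchange rule.

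$(*)$ Property (S2) survives if an unused relation $r_i^{n_i}=1$ is deleted, or replaced by another relation true in $P$, provided that some $\pi$-power of $r_i^{n_i}$ is a consequence over $G_j$ of the new list.

Let $E\le G_j$ be elementary with finite image in $P$. Its torsion elements have $2$-power order by Lemma 2.4(a). So $M=\ker(E\to P)$ is torsion-free, and hence infinite cyclic. For $1\ne x\in M$, let $\sqrt x$ be the group of elements of $M$ that have a $\pi$-power in $\langle x\rangle$. These groups are normal in $E$, and any two of them are nested.

**Claim 1.** Two unused words $r_i,r_k$ of infinite order in $G_j$ do not lie in conjugate elementary subgroups.

Otherwise, after conjugation, $\sqrt{r_i^{n_i}}$ and $\sqrt{r_k^{n_k}}$ are nested, and $(*)$ deletes one of the two relations. This argument uses only the minimality of the number of relations.

**Claim 2.** Every unused $r_k$ has infinite order in $G_j$.

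Suppose not. By repeated use of Lemma 3.5, $r_k$ is trivial in $G_j$, or it equals in $G_j$ an element $w$ of a subgroup that was filled in some earlier $G_{j'}$. That subgroup is conjugate to $E(r_i)$ for a relation $i$ unused at stage $j'$.

In the first case $(*)$ deletes relation $k$. In the second case, replace $r_k$ by $w$, using $(*)$. If $w$ has finite order in $G_{j'}$, then $w^{n_k}=1$ there and relation $k$ can be deleted. Otherwise the argument of Claim 1 at stage $j'$ deletes a relation. Each case contradicts minimality.

For an unused relation, put $E_i=E(r_i)$ and $\langle\rho_i\rangle=\sqrt{r_i^{n_i}}$.

**Claim 3.** $\ell(E_i)\ll\ell(\rho_i)\asymp R_i$.

Clearly $\ell(\rho_i)\le R_i$. Let $u$ generate $E_i^+$ modulo $\Phi=\Phi(E_i)$. Write $\rho_i\in u^m\Phi$ with $m>0$, and $r_i\in u^t\Phi$.

In case (II), $q$ divides $m$, because $r_i^{n_i}$ is a $\pi$-power of $\rho_i^{\pm1}$. Put $r'=u$ and $n'=m|\Phi|$. Then $r'^{\,n'}=\rho_i^{|\Phi|}$.

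In case (I), let $t_0=\gcd(t,m)$. Choose $a$ coprime to $n_i$ with $at\equiv t_0\pmod m$. Choose $b$ so that $r'=r_i^a\rho_i^b$ lies in $u^{t_0}\Phi$. Then $r'$ has order $n'=n_i$ in $P$, and $n_i\le|\Phi|m/t_0$.

In both cases $m\gg1$ and $n'\ell(r')\le|\Phi|\,\ell(\rho_i)$. By (T2), $r'$ is conjugate in $G_j$ to a word $r''$ with $n'|r''|\lesssim\ell(\rho_i)$. By $(*)$, replacing $r_i^{n_i}$ by $r''^{\,n'}$ gives a system. Minimality yields $R_i\lesssim\ell(\rho_i)$, which proves Claim 3.

Let $R$ be the least $R_i$ among the unused relations. Fill the conjugates of those $E_i$ with $R_i\asymp R$, using $\langle\rho_i\rangle$, and declare these relations used. By Claims 1–3 and condition 3, this is a filling $G_{j+1}$ at scale $R$. Since $\delta_{j+1}\asymp R$, condition 3 persists.

Condition 2 persists because each $\rho_i$ becomes a $\pi$-element of $\ker(P'\to P)$.

For condition 1, lift a $\pi$-element of $\ker(G_{j+1}\to P)$ to $x\in G_j$ by Lemma 3.5. If $x$ has finite order, it is a $\pi$-element because $K$ is torsion-free, so $x=1$. Otherwise, after conjugation, $x$ lies in a filled $E_i$ and has a $\pi$-power in $K\cap E_i=\langle\rho_i\rangle$. Then $x\in\langle\rho_i\rangle$ by the definition of $\rho_i$.

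After at most $s$ steps all relations are used, and $G_j=P$ by (S2). $\square$

*Proof of Theorems A–D.* Suppose that one of the theorems fails for some $s$, and for some $k$ in the case of Theorem C. For each $\nu$ choose a counterexample $P$ with $N=\nu$, and also with $\lambda=\nu$ in the case of Theorem D. By Proposition 7.1, $(P,\delta)$ is good. This already contradicts the failure of Theorem C or Theorem D.

For $\omega$-almost all $\nu$, the group $P$ is hyperbolic. By condition (ii) of Definition 5.1, its finitely generated torsion-free subgroups are undistorted, and hence quasiconvex. By Corollary 6.3, every finitely generated subgroup has a torsion-free subgroup of finite index, so it is quasiconvex too. The same corollary then shows that it is separable. This contradicts the failure of Theorem A or Theorem B.

The remaining assertions of Theorem A hold because quasiconvex subgroups of hyperbolic groups are finitely presented, are closed under finite intersections, and have solvable membership problem [4]. $\square$
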